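\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\poly}{\mathrm{Poly}}
\newcommand{\crp}{\mathrm{CrP}}
\newcommand{\imp}{\mathrm{Imp}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ta}{\Theta}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}

\begin{document}

\title[Models for connectedness loci]{Locally connected models for
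polynomial connectedness loci of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M_d$ be the set of monic centered polynomials of degree $d$ with
connected Julia set. Already $\M_3$ fails to be locally connected. For
every $d$ we construct a monotone map of $\M_d$ onto a locally connected
continuum. It is the finest quotient of $\M_d$ defined by the
combinatorics of rational rays in the sense specified below, and its
image is a quotient of the space of critical portraits. Every
non-renormalizable polynomial with only repelling cycles, and every
Misiurewicz polynomial, is a one-point fiber. We also prove that $\M_d$
is locally connected at every combinatorially rigid polynomial with only
repelling cycles. In particular, Yoccoz's theorem on local connectivity
of the Mandelbrot set at such non-renormalizable parameters holds in all
degrees.
\end{abstract}

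\maketitle

\section{Introduction}

One way to understand a complicated continuum is to collapse its
complicated parts to points and to describe what remains. This is useful
if the collapsed sets are connected and not too large, and if the
remaining space is tame. Here we carry out this procedure for parameter
spaces of complex polynomials. We begin with the terminology.

\begin{defn}[Locally connected models]
A continuous map is \emph{monotone} if its \emph{fibers}
(point-preimages) are connected. A \emph{locally connected model} of a
continuum $X$ is a continuous map of $X$ onto a locally connected
continuum.
\end{defn}

In the plane such models are well understood. Kiwi \cite{kiw04}
constructed them for connected Julia sets of polynomials without
irrationally neutral cycles. Blokh, Curry and Oversteegen then found a
purely topological construction.

\begin{thm}[\cite{bco11}]
Let $X$ be a plane continuum which is the boundary of its unbounded
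complementary domain. Then $X$ has a monotone locally connected model
through which all other such models factor.
\end{thm}

This finest model may be a single point. Blokh, Oversteegen and Timorin
\cite{bot16} gave conditions which rule this out, and applied them to
Julia sets. Thus there are two tasks: to build a locally connected
quotient, and to show that it remembers something. We address both for
the following spaces.

\begin{defn}[Connectedness locus]
Let $\poly_d\cong\C^{d-1}$ be the space of monic centered polynomials of
degree $d\ge2$. The \emph{connectedness locus} $\M_d\subset\poly_d$
consists of the polynomials with connected Julia set.
\end{defn}

The Mandelbrot set $\M_2$ has a monotone locally connected model, the
pinched disk of Douady and Thurston \cite{dou93,thu09}. Yoccoz proved
that $\M_2$ is locally connected at each parameter which has only
repelling cycles and is not infinitely renormalizable \cite{hub93}. Both
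results use that pairs of parameter rays cut $\M_2$ into connected
pieces.

This planar argument is not available for $d\ge3$, and the situation
there is different. The locus $\M_3$ is not locally connected
\cite{lav89,ey99}, and combinatorial rigidity fails in it \cite{hen03}.
Kiwi \cite{kiw05} related critical portraits to the boundary of the shift
locus. Blokh, Oversteegen, Ptacek and Timorin \cite{bopt20} modeled
certain spaces of dendritic polynomials of any degree. The only model of
a whole higher degree locus known to us is the cubic one of Blokh,
Oversteegen and Timorin \cite{bot21}. It corresponds to the quotient of
the pinched disk in which the main cardioid and all small Mandelbrot sets
are collapsed. As for Yoccoz's theorem, Kozlovski and van Strien
\cite{kvs09} proved its rigidity part in all degrees. To our knowledge,
local connectivity of $\M_d$ at these parameters had not been
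established.

We replace planar separation by a maximum principle. It joins any
polynomial in $\M_d$ to the boundary of the shift locus by a continuum
along which the combinatorics hardly changes. The idea is suggested by
Rossi's local maximum principle \cite{ros60} and by the description of
the Shilov boundary of $\M_d$ due to Dujardin and Favre \cite{df08}; we
give a direct proof of what we need. To show that the quotient is large,
we use the part of the lamination generated by horseshoes. This is in the
spirit of the work on continuity of core entropy and of biaccessibility
dimension \cite{gt22,gao26}, and of the study of molecules in
\cite{gz26}. No result of these three papers is used.

\section{Statement of main results and applications}

We assume familiarity with basic polynomial dynamics \cite{mil06}. Put
$\T=\mathbb R/\mathbb Z$ and $\si(t)=dt$. A \emph{chord} is an unordered
pair of points of $\T$, also viewed as a segment in the closed unit disk.
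Chords converge if their endpoints do. A chord is \emph{rational} if its
endpoints are. For rational $t$, let $\per(t)$ be the period of the
$\si$-cycle into which $t$ eventually maps.

\begin{defn}[Rational laminations]
For $P\in\M_d$ and rational $t$, let $z_P(t)$ be the landing point of the
external ray of angle $t$. A \emph{leaf} of $P$ is a rational chord
$\{s,t\}$ with $s\ne t$ and $z_P(s)=z_P(t)$. The set $\la(P)$ of all
leaves is the \emph{rational lamination} of $P$. Polynomials with the
same rational lamination form a \emph{combinatorial class}. We call $P$
\emph{combinatorially rigid} if its class is $\{P\}$.
\end{defn}

Only finitely many rational rays land at any given point, and $\per$ has
the same value on all their angles. So we may write $\per(\ell)$ for a
leaf $\ell$.

The lamination $\la(P)$ can jump when $P$ is perturbed. However, the
landing pattern of a given pair of rays is stable unless $\per$ takes one
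of finitely many values depending on $P$. This suggests the following
notion.

\begin{defn}[Combinatorial models]
Polynomials $P,Q\in\M_d$ are \emph{almost equivalent}, $P\approx Q$, if
for some $n$ they have the same leaves $\ell$ with $\per(\ell)>n$. A
\emph{combinatorial model} of $\M_d$ is a continuous map of $\M_d$ onto a
Hausdorff space which is constant on every continuum consisting of
mutually almost equivalent polynomials.
\end{defn}

\begin{defn}[Critical portraits]
A \emph{critical portrait} $\Ta$ is a collection of finite sets
$\Ta_j\subset\T$ with pairwise disjoint convex hulls, such that
$|\Ta_j|\ge2$, $|\si(\Ta_j)|=1$ and $\sum(|\Ta_j|-1)=d-1$. The space of
critical portraits is denoted by $\crp_d$. The hulls divide
$\T\sm\bigcup\Ta_j$ into $d$ parts. If the orbit of $t$ avoids
$\bigcup\Ta_j$, then $t$ is \emph{generic} for $\Ta$ and has an
\emph{itinerary} with respect to these parts. Let $\la(\Ta)$ be the set
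of pairs of distinct generic rational angles with equal itineraries.
\end{defn}

Our first theorem deals with local connectivity.

\begin{thma}
For every $d\ge2$, the image of any combinatorial model of $\M_d$ is a
locally connected continuum, and is a continuous image of $\crp_d$. There
is a combinatorial model $m:\M_d\to Z_d$ through which all others factor,
and $m$ is monotone.
\end{thma}

By itself, Theorem A does not exclude that $Z_d$ is a point. We therefore
construct an explicit combinatorial model.

\begin{defn}[Strips]
A \emph{strip} $S$ is the convex hull of two disjoint non-degenerate
closed arcs of $\T$ with rational endpoints. Its \emph{sides} are the two
chords in its boundary. A chord \emph{traverses} $S$ if it has an
endpoint in each arc. A strip $S'$ lies \emph{inside} $S$ if the
interior of each arc of $S$ contains one arc of $S'$. We write $S'\to S$
if some $\si^n$, $n\ge0$, maps the two arcs of $S'$ homeomorphically onto
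the two arcs of $S$. The inverse map is the \emph{branch} of $S'\to S$.
It acts on chords traversing $S$, and takes sides to sides.
\end{defn}

\begin{defn}[Horseshoes]
A \emph{horseshoe} is a quadruple of strips $\Hc=(S,S_0,S_1,S_*)$ such
that $S_0$ and $S_1$ are disjoint and lie inside $S$, and $S_i\to S$ for
$i=0,1,*$. Let $h_0,h_1,h_*$ be the branches. For each sequence
$w\in\{0,1\}^{\mathbb N}$ the strips $h_{w_1}\cdots h_{w_k}(S)$ shrink to
a chord. These chords form a Cantor set $K_0(\Hc)$. Put
$K(\Hc)=h_*(K_0(\Hc))$.
\end{defn}

\begin{defn}[Essential lamination]
Let $\la$ be $\la(P)$ or $\la(\Ta)$. It \emph{carries} $\Hc$ if all sides
of the four strips belong to $\la$, and no element of $\la$ joins the two
sides of $S$ to each other. Let $\La_n$ be the closure of the union of
the sets $K(\Hc)$ over all horseshoes carried by $\la$ whose sides have
$\per>n$ at all endpoints. The set $\bigcap_n\La_n$ is the
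\emph{essential lamination}, denoted by $\La(P)$ or $\La(\Ta)$.
\end{defn}

\begin{thmb}
The equivalence relation $\La(P)=\La(Q)$ on $\M_d$ is closed, and the
quotient map $\M_d\to\Lc_d$ is a combinatorial model. The locally
connected continuum $\Lc_d$ is also the quotient of $\crp_d$ by the
relation $\La(\Ta)=\La(\Ta')$.
\end{thmb}

The main applications concern $\M_d$ itself. We say that a space is
\emph{locally connected at} a point, or at a subset, if that point or
subset has arbitrarily small connected neighborhoods.

\begin{thmc}
Suppose that all cycles of $P\in\M_d$ are repelling. Then $\M_d$ is
locally connected at the component of $P$ in its combinatorial class. In
particular, if $P$ is combinatorially rigid, then $\M_d$ is locally
connected at $P$.
\end{thmc}

A polynomial is \emph{Misiurewicz} if all its critical points eventually
map to repelling cycles.

\begin{thmd}
Suppose that $P\in\M_d$ is Misiurewicz, or is non-renormalizable with
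only repelling cycles. Then $\M_d$ is locally connected at $P$, and
$\{P\}$ is a fiber of both $\M_d\to Z_d$ and $\M_d\to\Lc_d$.
\end{thmd}

Misiurewicz polynomials may be renormalizable, so these models do not
collapse small copies of connectedness loci. They do collapse hyperbolic
components. In Subsection~\ref{ss:interior} we refine $m$ to a monotone
locally connected model which is also one-to-one on the interior of
$\M_d$.

Two limitations should be noted. Even the refined model collapses the
boundary of each hyperbolic component, so for $d=2$ it is coarser than
the pinched disk. Also, we do not prove that the natural map
$Z_d\to\Lc_d$ is a homeomorphism.

\section{Proof of Theorem A}

We first collect the known facts about rays and portraits that we use.
Then we prove the maximum principle and deduce Theorem A.

\subsection{Basic definitions}

Let $G_P$ be the Green function of $P\in\poly_d$, and let $G(P)$ be the
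maximum of $G_P$ over the critical points. The function $G$ is
continuous, proper and plurisubharmonic, and $\M_d=\{G=0\}$ \cite{bh88}.
The B\"ottcher coordinate $\varphi_P(z)$ is defined for $G_P(z)>G(P)$, is
holomorphic in $(P,z)$, and satisfies $\log|\varphi_P|=G_P$. A ray is
\emph{smooth} if it does not run into an iterated preimage of a critical
point.

\begin{defn}[Stable angles]
A rational angle $t$ is \emph{stable} for $P\in\poly_d$ if the rays of
angles $\si^j(t)$, $j\ge0$, are smooth, and the orbit of the landing
point $z_P(t)$ contains no critical point and no parabolic point.
\end{defn}

A polynomial has finitely many parabolic cycles, and finitely many cycles
which meet critical orbits. Hence, for $P\in\M_d$, all angles with
sufficiently large $\per$ are stable.

\begin{lem}[{\cite{dh84}, \cite[Appendix B]{gm93}}]\label{l:stable}
If $s$ and $t$ are stable for $P$, then for all $Q\in\poly_d$ close to
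$P$ they are stable for $Q$, and $z_Q(s)=z_Q(t)$ if and only if
$z_P(s)=z_P(t)$.
\end{lem}

For $r>0$ let $\Sigma_r$ be the set of $P\in\poly_d$ such that $G_P(c)=r$
at every critical point $c$. For $P\in\Sigma_r$, the sets of angles of
the rays which run into the critical points form a critical portrait. The
next theorem is due to Goldberg \cite{gol94} and Kiwi \cite{kiw05}; see
also \cite{df08} and, for the topology of $\crp_d$, \cite{thu20}.

\begin{thm}\label{t:portraits}
The space $\crp_d$ is a locally connected continuum. For each
$\Ta\in\crp_d$ and $r>0$ there is a unique $P_{\Ta,r}\in\Sigma_r$ with
portrait $\Ta$, and it depends continuously on $(\Ta,r)$. A rational
angle is stable for $P_{\Ta,r}$ if and only if it is generic for $\Ta$.
Two such rays land together if and only if their angles have the same
itinerary.
\end{thm}

\begin{defn}[Impressions of portraits \cite{kiw05}]
The \emph{impression} $\imp(\Ta)$ is the set of all limits of sequences
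$P_{\Ta_k,r_k}$ with $\Ta_k\to\Ta$ and $r_k\to0$. For $A\subset\crp_d$
put $\imp(A)=\bigcup_{\Ta\in A}\imp(\Ta)$. Put $\Ic=\imp(\crp_d)$.
\end{defn}

Impressions are non-empty subsets of $\M_d$. They are upper
semicontinuous: if $\Ta_k\to\Ta$, $P_k\in\imp(\Ta_k)$ and $P_k\to P$,
then $P\in\imp(\Ta)$. In particular, $\Ic$ is compact.

\subsection{Proof of Theorem A}

The first lemma shows that every combinatorial model collapses each
impression.

\begin{lem}\label{l:imp}
If $A\subset\crp_d$ is a continuum or a point, then $\imp(A)$ is compact
and connected. If $P\in\imp(\Ta)$, then $\la(P)$ and $\la(\Ta)$ agree on
the angles with sufficiently large $\per$. In particular, the polynomials
in $\imp(\Ta)$ are mutually almost equivalent.
\end{lem}

\begin{proof}
Since $\crp_d$ is locally connected, there are connected open sets $A_n$
whose closures decrease to $A$. Then $\imp(A)$ is the decreasing
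intersection of the continua
\[\ol{\{P_{\Ta,r}:\ \Ta\in A_n,\ 0<r<1/n\}}.\]

Let $P=\lim P_{\Ta_k,r_k}$ with $\Ta_k\to\Ta$ and $r_k\to0$. If $\per(s)$
and $\per(t)$ are large, then $s,t$ are stable for $P$ and generic for
$\Ta$. Apply Lemma~\ref{l:stable} at $P_{\Ta,1}$. For large $k$ it shows
that $s,t$ are generic for $\Ta_k$, and that $\{s,t\}\in\la(\Ta_k)$ if
and only if $\{s,t\}\in\la(\Ta)$. Now apply the same lemma at $P$. For
large $k$ it shows that $\{s,t\}\in\la(\Ta_k)$ if and only if
$\{s,t\}\in\la(P)$.
\end{proof}

The set $\Ic$ is only a part of the boundary of $\M_d$ when $d\ge3$. We
reach it from the rest of $\M_d$ by the following maximum principle.

\begin{lem}\label{l:max}
Let $h$ be a polynomial function on $\poly_d$, let $N$ be a bounded open
set which meets $\M_d$, and let $r>0$. Then the maximum of $|h|$ on
$\ol N\cap\{G\le r\}$ is attained at a point of $\partial N\cup\Sigma_r$.
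\end{lem}

\begin{proof}
Mark the critical points. That is, parameterize $\poly_d$ by the points
$x=(c_1,\dots,c_{d-1},a)$ with $\sum c_i=0$, setting
\[P_x(z)=a+d\int_0^z\prod_i(\zeta-c_i)\,d\zeta .\]
These points form a vector space of dimension $d-1$, and $x\mapsto P_x$
is proper and onto. Put $g_i(x)=G_{P_x}(c_i)$. Let $E$ be the compact set
of $x$ with $P_x\in\ol N$ and $G(P_x)\le r$. Among the points of $E$ at
which $|h(P_x)|$ is maximal, choose a point $x_0$ of largest Euclidean
norm.

Suppose that $P_{x_0}\in N\sm\Sigma_r$. Then $g_i(x_0)=r$ for at most
$d-2$ indices $i$. For each of them the critical value has potential
$dr>r$. So the function $\varphi_{P_x}(P_x(c_i))$ is holomorphic near
$x_0$, and its modulus is $e^{dg_i(x)}$. The common level set of these
functions through $x_0$ has positive dimension. Hence it contains a
non-constant analytic disk centered at $x_0$.

On this disk $g_i=r$ for the chosen indices. If the disk is small, then
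$g_i<r$ on it for the other indices, and the disk lies in $E$. By the
maximum principle, $|h(P_x)|$ is constant on the disk. Then the norm of
$x$ is maximal at its center, which is impossible for a non-constant
analytic disk.
\end{proof}

\begin{lem}\label{l:join}
Let $P\in\M_d$, and let $h$ be a polynomial function on $\poly_d$ with
$h(P)\ne0$. Then some compact connected subset of $\M_d\sm\{h=0\}$
contains $P$ and meets $\Ic$.
\end{lem}

\begin{proof}
Let $E=\{Q\in\M_d:|h(Q)|\ge|h(P)|/2\}$. We claim that the component of
$P$ in $E$ meets $\Ic$. If not, then $P$ lies in an open and closed
subset $E'$ of $E$ which misses $\Ic$. Choose a bounded open set
$N\supset E'$ in $\poly_d$ whose closure misses $\Ic$ and $E\sm E'$.

Then $|h|<|h(P)|/2$ on $\M_d\cap\partial N$. By compactness, for small
$r$ we have $|h|<|h(P)|$ on $\{G\le r\}\cap\partial N$. Moreover,
$\Sigma_r$ misses $\ol N$ for small $r$, because $\Ic$ does. This
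contradicts Lemma~\ref{l:max}.
\end{proof}

We now choose $h$ so that it vanishes wherever a given ray can lose its
stability. Let
\[\Phi_n(Q,z)=\prod_{k\mid n}(Q^k(z)-z)^{\mu(n/k)}\]
be the dynatomic polynomial, where $\mu$ is the M\"obius function. It is
a polynomial in $(Q,z)$, monic in $z$. Its roots are the periodic points
of exact period $e$ such that either $n=e$, or $n=eq$ and the multiplier
is a primitive $q$-th root of unity \cite[Section 4.1]{sil07}. Define
polynomial functions on $\poly_d$ by
\[u_p(Q)=\prod_{\Phi_p(Q,z)=0}\big((Q^p)'(z)-1\big),\qquad
v_{j,e}(Q)=\prod_{Q'(c)=0}\Phi_e(Q,Q^j(c)),\]
where the roots are counted with multiplicity.

\begin{defn}[Good angles]
Let $P\in\M_d$ and let $t$ be rational. Let $p=\per(t)$, let $j\ge0$ be
the least integer such that $\si^j(t)$ is periodic, and let $e$ be the
exact period of the point $z_P(\si^j(t))$. Put $h_{t,P}=u_p\,v_{j,e}$.
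The angle $t$ is \emph{good} for $P$ if $h_{t,P}(P)\ne0$.
\end{defn}

\begin{lem}\label{l:good}
Let $P\in\M_d$.
\begin{enumerate}
\item If $C\subset\M_d$ is connected, $P\in C$, and $h_{t,P}$ has no
zeros on $C$, then $t$ is stable for all $Q\in C$.
\item An angle which is good for $P$ is stable for $P$, and is good for
all $Q\in\M_d$ close to $P$.
\item All angles with sufficiently large $\per$ are good for $P$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that a ray of exact period $p$ lands at a parabolic point of
$Q$. If this point has period $e'$ and its multiplier has order $q$, then
$p=e'q$, and so $u_p(Q)=0$. Thus the angles in the cycle of $\si^j(t)$
are stable throughout $C$. By Lemma~\ref{l:stable} their landing pattern
is constant on $C$. So $z_Q(\si^j(t))$ is repelling and has exact period
$e$ for all $Q\in C$. If the orbit of $z_Q(t)$ contained a critical point
$c$, then $Q^j(c)$ would lie in this cycle, and $v_{j,e}(Q)$ would
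vanish.

(2) Apply (1) to $C=\{P\}$. By Lemma~\ref{l:stable}, the number $e$ is
the same for nearby $Q$. Hence $h_{t,Q}=h_{t,P}$, and this function does
not vanish near $P$.

(3) Since $P$ has finitely many parabolic cycles, $u_p(P)=0$ for only
finitely many $p$. Since the critical orbits meet finitely many cycles,
only finitely many $e$ satisfy $v_{j,e}(P)=0$ for some $j$. Finally,
$e\to\infty$ as $p\to\infty$, because only finitely many rays land at
periodic points of a given period.
\end{proof}

\begin{lem}\label{l:CP}
For every $P\in\M_d$ there is a compact connected set $C(P)\subset\M_d$
which contains $P$, meets $\Ic$, and has the following property. If
$Q\in C(P)$, and the angles $s,t$ are good for $P$ and stable for $Q$,
then $z_Q(s)=z_Q(t)$ if and only if $z_P(s)=z_P(t)$. In particular,
$Q\approx P$ for all $Q\in C(P)$.
\end{lem}

\begin{proof}
Enumerate the good angles as $t_1,t_2,\dots$. Let $C_n$ be the set given
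by Lemma~\ref{l:join} for $h=\prod_{i\le n}h_{t_i,P}$. By
Lemmas~\ref{l:good} and~\ref{l:stable}, the landing pattern of
$t_1,\dots,t_n$ is constant on $C_n$.

Let $C(P)$ be the Hausdorff limit of a subsequence of the sets $C_n$. It
is connected, contains $P$ and meets $\Ic$. Each $Q\in C(P)$ is a limit
of polynomials $Q_n\in C_n$ along this subsequence. For large $n$, the
rays $s,t$ land together for $Q_n$ exactly when they do for $P$. By
Lemma~\ref{l:stable} applied at $Q$, this happens exactly when they land
together for $Q$. The last claim follows from Lemma~\ref{l:good}(3).
\end{proof}

We can now prove the first main theorem.

\begin{thma}
For every $d\ge2$, the image of any combinatorial model of $\M_d$ is a
locally connected continuum, and is a continuous image of $\crp_d$. There
is a combinatorial model $m:\M_d\to Z_d$ through which all others factor,
and $m$ is monotone.
\end{thma}

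\begin{proof}
Let $F:\M_d\to Y$ be a combinatorial model. By Lemma~\ref{l:imp}, $F$
takes a single value $\widehat F(\Ta)$ on $\imp(\Ta)$. The map
$\widehat F:\crp_d\to Y$ is continuous, because impressions are upper
semicontinuous. It is onto, because $F$ is constant on each set $C(P)$,
and $C(P)$ meets an impression. A Hausdorff continuous image of a locally
connected continuum is a locally connected continuum.

Consider all closed equivalence relations on $\M_d$ for which every
continuum of mutually almost equivalent polynomials lies in one class.
Their intersection $R$ is again such a relation. Let $m$ be the quotient
map of $R$. It is a combinatorial model, and all others factor through
it. The components of the $R$-classes also form a closed equivalence
relation of this kind, by the monotone-light factorization theorem. By
minimality it equals $R$. So $m$ is monotone.
\end{proof}

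\section{Proof of Theorem B}

\subsection{Basic properties of horseshoes}

We say that $P$ carries a horseshoe if $\la(P)$ does. We will use the
following part of Kiwi's characterization of rational laminations.

\begin{thm}[{\cite[Theorem 1.1]{kiw01}}]\label{t:closed}
Let $P\in\M_d$. A non-degenerate rational chord which is a limit of
leaves of $P$ is a leaf of $P$.
\end{thm}

\begin{lem}\label{l:pull}
Let $P\in\M_d$, and let $S'\to S$ with branch $h$. Suppose that the sides
of $S$ and $S'$ are leaves of $P$, and that the two sides of $S$ land at
different points. Then $h$ maps each leaf traversing $S$ to a leaf.
\end{lem}

\begin{proof}
Let $h$ be the inverse of $\si^n$. Cut the four rays of the sides of $S$
at the equipotential $\{G_P=1\}$, and join them by the two arcs of this
equipotential which correspond to the arcs of $S$. With the two landing
points this gives a Jordan curve. Do the same for $S'$ at the level
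$d^{-n}$; its two landing points are different since their images are.

The map $P^n$ takes the second curve homeomorphically onto the first. By
the argument principle, it is a homeomorphism between the closed Jordan
domains. The inverse takes the ray of angle $t$ to the ray of angle
$h(t)$ for every $t$ in the arcs of $S$. So it preserves landing
together.
\end{proof}

The next lemma lets us discard any finite set of periods.

\begin{lem}\label{l:sub}
Suppose that $P\in\M_d$ carries $\Hc=(S,S_0,S_1,S_*)$.
\begin{enumerate}
\item Every non-degenerate rational chord in $K_0(\Hc)$, in $K(\Hc)$ or
in $\La(P)$ is a leaf of $P$.
\item Let $\ell\in K(\Hc)$, $\e>0$ and $n\ge1$. Then $P$ carries a
horseshoe $\Hc'=(S',S'_0,S'_1,S'_*)$ with the following properties. Its
sides belong to $K_0(\Hc)\cup K(\Hc)$ and have $\per>n$. The two sides of
$S'$ have different values of $\per$. All chords of $K(\Hc')$ are
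$\e$-close to $\ell$.
\item $K_0(\Hc)\cup K(\Hc)\subset\La(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a finite word $w$ in the letters $0,1$, write
$h_w=h_{w_1}\cdots h_{w_k}$.

(1) By Lemma~\ref{l:pull}, the sides of all strips $h_w(S)$ and
$h_*h_w(S)$ are leaves. So all chords of $K_0(\Hc)$ and $K(\Hc)$ are
limits of leaves. This holds for every horseshoe carried by $P$, and
hence for all chords of $\La(P)$. Apply Theorem~\ref{t:closed}.

(2) The four strips $h_w(S)$ with $w$ of length two are disjoint and lie
inside $S$. So they are linearly ordered between the sides of $S$. Let
$u,v$ be the words of the two middle ones.

Periodic sequences give periodic chords of $K_0(\Hc)$, and each of the
four strips contains infinitely many of them. Choose such chords
$\ell^-,\ell^+$ in the first and in the last strip, with different
periods, both greater than $n$. Let $S'$ be the strip between $\ell^-$
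and $\ell^+$. Choose a long word $w$ such that $\ell$ traverses
$h_*h_w(S)$. Put
\[S'_0=h_u(S'),\qquad S'_1=h_v(S'),\qquad S'_*=h_*h_w(S').\]
These strips form a horseshoe with the required properties. Its sides are
leaves by (1). The sides of $S'$ land at different points because their
periods differ.

(3) By (2), $K(\Hc)\subset\La_n$ for every $n$. The same applies to the
horseshoe $(S,S_0,S_1,S)$, whose set $K$ is $K_0(\Hc)$.
\end{proof}

\subsection{Proof of Theorem B}

We recall the statement.

\begin{thmb}
The equivalence relation $\La(P)=\La(Q)$ on $\M_d$ is closed, and the
quotient map $\M_d\to\Lc_d$ is a combinatorial model. The locally
connected continuum $\Lc_d$ is also the quotient of $\crp_d$ by the
relation $\La(\Ta)=\La(\Ta')$.
\end{thmb}

\begin{proof}
Let $P_k\to P$ and $Q_k\to Q$ in $\M_d$, with $\La(P_k)=\La(Q_k)$. By
symmetry, it suffices to show that $\La(P)\subset\La(Q)$. Fix $n$ such
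that all angles with $\per>n$ are stable for both $P$ and $Q$.

Let $\Hc$ be a horseshoe carried by $P$ whose sides have $\per>n$, and
let $\ell\in K(\Hc)$. Such chords $\ell$ are dense in a set containing
$\La(P)$, so it is enough to prove that $\ell\in\La(Q)$. By
Lemma~\ref{l:stable}, $P_k$ carries $\Hc$ for all large $k$. By
Lemma~\ref{l:sub}(3),
\[K_0(\Hc)\cup K(\Hc)\subset\La(P_k)=\La(Q_k).\]

Given $\e>0$, take $\Hc'$ from Lemma~\ref{l:sub}(2). Its sides are
rational chords of $\La(Q_k)$. So they are leaves of $Q_k$ for all large
$k$, by Lemma~\ref{l:sub}(1). Their angles are stable for $Q$, so they
are leaves of $Q$ as well. The two sides of $S'$ have different periods,
and therefore land at different points for $Q$. Thus $Q$ carries $\Hc'$,
and $K(\Hc')\subset\La(Q)$. Since $\e$ is arbitrary, $\ell\in\La(Q)$.

So the relation is closed, and $\Lc_d$ is Hausdorff. By definition, the
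essential lamination depends only on the angles with large $\per$. Hence
almost equivalent polynomials have the same essential lamination, and the
quotient map is a combinatorial model.

For the same reason, Lemma~\ref{l:imp} gives $\La(P)=\La(\Ta)$ for
$P\in\imp(\Ta)$. Therefore the continuous surjection $\crp_d\to\Lc_d$
from the proof of Theorem A identifies $\Ta$ and $\Ta'$ exactly when
$\La(\Ta)=\La(\Ta')$.
\end{proof}

\section{Applications}

In this section we determine the fibers through polynomials with only
repelling cycles, and we prove Theorems C and D.

\subsection{Preliminaries on polynomials with only repelling cycles}

Fix $P\in\M_d$ all of whose cycles are repelling. The components of the
complement of a finite set in $\T$ are called its \emph{holes}.

\begin{thm}[\cite{kiw04}]\label{t:kiwi}
Let $\sim$ be the smallest closed equivalence relation on $\T$ containing
$\la(P)$. Its classes are finite and have disjoint convex hulls. The
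class of a rational angle $t$ consists of the angles of all rays landing
at $z_P(t)$, and these are rational. The map $\si$ sends classes onto
classes. If $(s,t)$ is a hole of a class, then $(\si(s),\si(t))$ is a
hole of its image. The quotient $D=\T/{\sim}$ is a dendrite, and any two
of its points are separated by a class of rational angles.
\end{thm}

Let $f:D\to D$ be the map induced by $\si$. A point of $D$ is
\emph{rational} if its class is, and then $\per$ is defined for it. By
Theorem~\ref{t:kiwi}, rational points are dense in every arc of $D$.

\begin{defn}[Germs]
A \emph{germ} at $x\in D$ is a component of $D\sm\{x\}$, or equivalently
a hole of the class $x$. By Theorem~\ref{t:kiwi}, $f$ acts on germs. An
arc starting at $x$ determines a germ, and two arcs with the same germ
share an initial subarc. A germ \emph{along} an arc $A$ is the germ of a
subarc of $A$ starting at an interior point of $A$.
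\end{defn}

Let $x\ne y$ be rational cutpoints of $D$. Consider the hole of $x$
containing $y$ and the hole of $y$ containing $x$. The two chords which
bound these holes are leaves with different landing points. They are the
sides of a strip, which we denote by $S(x,y)$.

\begin{lem}\label{l:germ}
Let $B$ be an arc with germ $\ga$, and let $k\ge0$. Then $f^k$ maps some
initial subarc $B'$ of $B$ homeomorphically onto an arc with germ
$f^k(\ga)$. Moreover, $S(x,y)\to S(f^k(x),f^k(y))$ for any two rational
points $x\ne y$ in the interior of $B'$.
\end{lem}

\begin{proof}
Let $\ga$ be the hole $(s,t)$. Choose $\e>0$ so small that $\si^k$ is
injective and preserves the circular order on
$(s,s+\e)\cup(t-\e,t)$, and maps this set into the hole $f^k(\ga)$.

The classes of the interior points of a short initial subarc $B'$ are
contained in the union of these two intervals, because $\sim$ is closed.
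Each of them meets both intervals, because it separates the two ends of
$B$. So $\si^k$ maps these classes onto distinct classes, which are
nested in the same order. It also maps the two arcs between any two of
them homeomorphically onto the two arcs between their images. Both claims
follow.
\end{proof}

\begin{lem}\label{l:horse}
Let $A\subset D$ be an arc in which, for some $n$, the rational points
with $\per\le n$ are dense. Then $\La(P)$ contains infinitely many leaves
which separate the classes of the two endpoints of $A$, and $\per$ is
unbounded on these leaves.
\end{lem}

\begin{proof}
Let $\Gc$ be the set of germs at periodic points with $\per\le n$ which
are iterated images of germs along $A$. This set is finite and non-empty,
and its elements are periodic. Say that $\ga\in\Gc$ \emph{leads to}
$\ga'\in\Gc$ if along every arc with germ $\ga$ there is a germ which is
eventually mapped to $\ga'$. By Lemma~\ref{l:germ}, this relation is
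transitive.

Every $\ga\in\Gc$ leads to some element of $\Gc$. Indeed, by
Lemma~\ref{l:germ} some arc with germ $\ga$ is a homeomorphic iterated
image of a subarc of $A$. So along each of its initial subarcs there is a
germ which is eventually mapped into $\Gc$. Since $\Gc$ is finite, one
element of $\Gc$ occurs for arbitrarily short subarcs. It follows that
some $\ga\in\Gc$ leads to itself.

Let $\ga$ be based at $y$, and let $\si^k$ fix the endpoints of its hole.
By Lemma~\ref{l:germ}, a short arc $B_0$ with germ $\ga$ admits an
inverse branch $g:B_0\to B_0$ of $f^k$ which fixes $y$. The arcs
$g^j(B_0)$ shrink to $y$, since the corresponding branch of $\si^{-k}$ is
a contraction.

There is a germ along $B_0$, and also a germ along $A$, which is
eventually mapped to $\ga$. By Lemma~\ref{l:germ}, on a short initial
subarc $B_1\subset B_0$ we get two inverse branches of iterates of $f$:
a branch $g'$ into the interior of $B_0$, and a branch $g_*$ into the
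interior of $A$. For suitable $j<j'$, the arcs $g^jg'(B_1)$ and
$g^{j'}g'(B_1)$ are disjoint and lie in the interior of $B_1$.

Choose rational points $x_1,x_2$ in the interior of $B_1$ such that both
arcs lie strictly between them. Let $S=S(x_1,x_2)$. Let $S_0,S_1,S_*$ be
the strips determined by the images of $x_1,x_2$ under $g^jg'$,
$g^{j'}g'$ and $g_*$, respectively. By Lemma~\ref{l:germ} these four
strips form a horseshoe $\Hc$ carried by $P$. By Lemma~\ref{l:sub}, the
set $K(\Hc)\subset\La(P)$ contains leaves with arbitrarily large $\per$.
They separate the two sides of $S_*$, and hence the classes of the
endpoints of $A$.
\end{proof}

\begin{lem}\label{l:determine}
Let $Q\in\M_d$. Suppose that any two distinct classes of $\sim$ are
separated by infinitely many common leaves of $P$ and $Q$. Then
$\la(Q)=\la(P)$.
\end{lem}

\begin{proof}
Let $\{s,t\}$ be a leaf of $Q$. If $s\not\sim t$, then infinitely many
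leaves of $Q$ cross it. They all have to land at $z_Q(s)$, which is
impossible. So $\la(Q)\subset\la(P)$.

Conversely, let $x$ be a rational class with at least two elements, and
let $(s,t)$ be one of its holes. Take an arc $[x,y_1]$ in this germ, and
points $y_j\to x$ on it. Let $\ell_j$ be a common leaf separating $x$
from $y_j$. Its class lies on the arc between $x$ and $y_j$, so its
endpoints can accumulate only at $s$ and $t$. Since every $\ell_j$
separates $x$ from $y_1$, we get $\ell_j\to\{s,t\}$. By
Theorem~\ref{t:closed}, $\{s,t\}$ is a leaf of $Q$. This holds for all
holes of $x$, so all rays of the class $x$ land together for $Q$.
\end{proof}

\subsection{Main applications: fibers and local connectivity}

The following condition says that finitely many cycles of rays generate a
puzzle which separates all points.

\begin{defn}[Finite depth]
A polynomial $P\in\M_d$ with only repelling cycles has \emph{finite
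depth} if, for some $n$, any two points of $D$ are separated by a
rational point with $\per\le n$.
\end{defn}

\begin{cor}\label{c:class}
Let $P,Q\in\M_d$, and suppose that all cycles of $P$ are repelling.
\begin{enumerate}
\item If $Q\approx P$, then $\la(Q)=\la(P)$.
\item If $P$ has finite depth and $\La(Q)=\La(P)$, then $\la(Q)=\la(P)$.
Thus the fiber of $\M_d\to\Lc_d$ through $P$ is exactly the combinatorial
class of $P$.
\end{enumerate}
\end{cor}

\begin{proof}
We verify the hypothesis of Lemma~\ref{l:determine} for the endpoints of
an arbitrary arc $A\subset D$.

(1) Suppose that $P$ and $Q$ have the same leaves with $\per>n$. If $A$
contains infinitely many rational points with $\per>n$, their classes
provide the required leaves. Otherwise the rational points with
$\per\le n$ are dense in $A$, and Lemma~\ref{l:horse} provides them.

(2) Lemma~\ref{l:horse} applies to $A$. The leaves it gives lie in
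$\La(P)=\La(Q)$, so they are leaves of $Q$ by Lemma~\ref{l:sub}(1).
\end{proof}

\begin{thmc}
Suppose that all cycles of $P\in\M_d$ are repelling. Then $\M_d$ is
locally connected at the component of $P$ in its combinatorial class. In
particular, if $P$ is combinatorially rigid, then $\M_d$ is locally
connected at $P$.
\end{thmc}

\begin{proof}
By Lemma~\ref{l:stable}, a limit of polynomials from the class of $P$ is
almost equivalent to $P$. By Corollary~\ref{c:class}(1), the class is
therefore compact, and so is the component $X$ of $P$ in it. Let $U$ be a
neighborhood of $X$ in $\M_d$. We show that the component of $U$
containing $X$ is a neighborhood of $X$. Suppose not. Then there are
$P_k\to P'\in X$ such that no $P_k$ lies in that component.

Take the sets $C(P_k)$ from Lemma~\ref{l:CP}, and portraits $\Ta_k$ such
that $C(P_k)$ meets $\imp(\Ta_k)$. Passing to a subsequence, assume that
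$\Ta_k\to\Ta$ and that $C(P_k)$ converges to a compact connected set $C$.
Then $C$ contains $P'$ and meets $\imp(\Ta)$.

We claim that every $Q\in C$ is almost equivalent to $P'$. Write
$Q=\lim Q_k$ with $Q_k\in C(P_k)$. Angles $s,t$ with large $\per$ are
good for $P'$ and stable for $Q$. For large $k$ they are good for $P_k$
and stable for $Q_k$. By Lemma~\ref{l:stable}, the two rays land together
for $P'$ exactly when they do for $P_k$, and for $Q$ exactly when they do
for $Q_k$. By Lemma~\ref{l:CP}, the answers for $P_k$ and $Q_k$ agree.
This proves the claim.

By Lemma~\ref{l:imp} and Corollary~\ref{c:class}(1), the connected set
$C\cup\imp(\Ta)$ lies in the class of $P$. Hence it lies in $X$.

Since $\crp_d$ is locally connected, there are compact connected sets
$A_k$ which contain $\Ta_k$ and $\Ta$ and shrink to $\Ta$. By
Lemma~\ref{l:imp}, the set $C(P_k)\cup\imp(A_k)$ is connected. It
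contains $P_k$ and meets $X$. As $k\to\infty$, these sets accumulate only
on $C\cup\imp(\Ta)\subset X$. So they lie in $U$ for large $k$, a
contradiction.
\end{proof}

To apply these results we use the known rigidity theorems. Recall that
$P$ is \emph{non-renormalizable} if no iterate of $P$ has a
polynomial-like restriction of degree at least two whose filled Julia set
is a connected proper subset of that of $P$.

\begin{thm}[\cite{kvs09}]\label{t:kvs}
Let $P\in\M_d$ be non-renormalizable, with only repelling cycles. Then
the pieces of its Yoccoz puzzle shrink to points. Moreover, no other
polynomial in $\M_d$ with only repelling cycles has the same rational
lamination.
\end{thm}

\begin{thmd}
Suppose that $P\in\M_d$ is Misiurewicz, or is non-renormalizable with
only repelling cycles. Then $\M_d$ is locally connected at $P$, and
$\{P\}$ is a fiber of both $\M_d\to Z_d$ and $\M_d\to\Lc_d$.
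\end{thmd}

\begin{proof}
First, $P$ has finite depth. In the non-renormalizable case this follows
from Theorem~\ref{t:kvs}, since the puzzle is cut out by finitely many
cycles of rays and their preimages. In the Misiurewicz case the Julia set
is the dendrite $D$. Cut it into small pieces by finitely many rational
points. By subhyperbolicity, the iterated pullbacks of these pieces
shrink to points.

Second, $P$ is combinatorially rigid. Let $\la(Q)=\la(P)$. For each $n$,
the $d^n$ fixed points of $P^n$ are distinct landing points of periodic
rays. The same rays land at $d^n$ distinct fixed points of $Q^n$. Thus
every periodic point of $Q$ is a landing point of a periodic ray, and no
iterate of $Q$ has a multiple fixed point. So all cycles of $Q$ are
repelling. Now $Q=P$ by Theorem~\ref{t:kvs}, or, in the Misiurewicz case,
by the combinatorial rigidity of Misiurewicz polynomials
\cite{bfh92,kiw05}.

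By Theorem C, $\M_d$ is locally connected at $P$. By
Corollary~\ref{c:class}(2), $\{P\}$ is a fiber of $\M_d\to\Lc_d$. This
map factors through $m$, so $\{P\}$ is a fiber of $m$ as well.
\end{proof}

\subsection{Models which retain the interior}\label{ss:interior}

Let $U$ be a component of the interior of $\M_d$. The critical orbits are
locally uniformly bounded on $U$. Hence the family is $J$-stable there
\cite[Chapter 4]{mcm94}, and $\la(P)$ is constant on $U$. It follows that
$m$ is constant on $\ol U$. The interior can be restored without losing
local connectivity.

\begin{thm}
For every $d\ge2$ there is a monotone map of $\M_d$ onto a locally
connected continuum for which each interior point of $\M_d$, and each
polynomial from Theorem D, is a one-point fiber.
\end{thm}

\begin{proof}
Let $\delta(P)$ be the Euclidean distance from $P$ to $\partial\M_d$.
Define
\[m'(P)=\big(m(P),\ \delta(P),\ \delta(P)P\big)
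\in Z_d\times\mathbb R\times\C^{d-1}.\]
Interior points are one-point fibers of $m'$. The other fibers are the
sets $m^{-1}(z)\cap\partial\M_d$. In particular, the polynomials from
Theorem D are one-point fibers.

Let us show that $m'$ is monotone. By the maximum principle for $G$, the
set $\poly_d\sm\M_d$ has no bounded components, so it is connected. Hence
the complement of each interior component $U$ is connected. By
unicoherence of Euclidean space, $\partial U$ is connected.

Suppose that $m^{-1}(z)\cap\partial\M_d$ splits into two disjoint
non-empty compact sets. Each interior component $U$ which meets
$m^{-1}(z)$ is contained in it, and $\partial U$ lies in one of the two
sets. Add $U$ to that set. The two enlarged sets are closed, because a
point of $U$ close to $\partial\M_d$ is equally close to $\partial U$.
This splits the connected set $m^{-1}(z)$, a contradiction.

It remains to check that the image is locally connected at each of its
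points. This is clear at the images of interior points. Suppose that
$m'(P_k)\to m'(P)$ with $P\in\partial\M_d$. Then $\delta(P_k)\to0$. The
segment from $P_k$ to a nearest point $P_k'$ of $\partial\M_d$ lies in
$\M_d$, and the diameter of its image tends to zero. The points
$m'(P_k')$ converge to $m'(P)$ in
$m'(\partial\M_d)=Z_d\times\{0\}\times\{0\}$, which is locally connected
by Theorem A. So $m'(P_k)$ and $m'(P)$ are joined by continua whose
diameters tend to zero.
\end{proof}

\begin{thebibliography}{BOPT20}

\bibitem[BFH92]{bfh92} B.~Bielefeld, Y.~Fisher, J.~Hubbard, \emph{The
classification of critically preperiodic polynomials as dynamical
systems}, J. Amer. Math. Soc. \textbf{5} (1992), 721--762.

\bibitem[BCO11]{bco11} A.~Blokh, C.~Curry, L.~Oversteegen, \emph{Locally
connected models for Julia sets}, Adv. Math. \textbf{226} (2011),
1621--1661.

\bibitem[BOPT20]{bopt20} A.~Blokh, L.~Oversteegen, R.~Ptacek, V.~Timorin,
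\emph{Laminational models for some spaces of polynomials of any degree},
Mem. Amer. Math. Soc. \textbf{265} (2020).

\bibitem[BOT16]{bot16} A.~Blokh, L.~Oversteegen, V.~Timorin,
\emph{Non-degenerate locally connected models for plane continua and
Julia sets}, arXiv:1605.02691.

\bibitem[BOT21]{bot21} A.~Blokh, L.~Oversteegen, V.~Timorin, \emph{A
model of the cubic connectedness locus}, arXiv preprint, 2021.

\bibitem[BH88]{bh88} B.~Branner, J.~Hubbard, \emph{The iteration of cubic
polynomials, Part I}, Acta Math. \textbf{160} (1988), 143--206.

\bibitem[Dou93]{dou93} A.~Douady, \emph{Descriptions of compact sets in
$\C$}, in: Topological Methods in Modern Mathematics, Publish or Perish,
1993, 429--465.

\bibitem[DH84]{dh84} A.~Douady, J.~Hubbard, \emph{\'Etude dynamique des
polyn\^omes complexes I, II}, Publ. Math. Orsay, 1984--85.

\bibitem[DF08]{df08} R.~Dujardin, C.~Favre, \emph{Distribution of
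rational maps with a preperiodic critical point}, Amer. J. Math.
\textbf{130} (2008), 979--1032.

\bibitem[EY99]{ey99} A.~Epstein, M.~Yampolsky, \emph{Geography of the
cubic connectedness locus: intertwining surgery}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{32} (1999), 151--185.

\bibitem[Gao26]{gao26} Y.~Gao, \emph{Continuity of biaccessibility
dimension for polynomials}, arXiv:2610.22870.

\bibitem[GT22]{gt22} Y.~Gao, G.~Tiozzo, \emph{The core entropy for
polynomials of higher degree}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[GZ26]{gz26} Y.~Gao, J.~Zeng, \emph{Polynomials in molecules},
arXiv:2601.18605.

\bibitem[Gol94]{gol94} L.~Goldberg, \emph{On the multiplier of a
repelling fixed point}, Invent. Math. \textbf{118} (1994), 85--108.

\bibitem[GM93]{gm93} L.~Goldberg, J.~Milnor, \emph{Fixed points of
polynomial maps, Part II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26}
(1993), 51--98.

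\bibitem[Hen03]{hen03} C.~Henriksen, \emph{The combinatorial rigidity
conjecture is false for cubic polynomials}, Trans. Amer. Math. Soc.
\textbf{355} (2003), 3625--3639.

\bibitem[Hub93]{hub93} J.~Hubbard, \emph{Local connectivity of Julia sets
and bifurcation loci: three theorems of J.-C.~Yoccoz}, in: Topological
Methods in Modern Mathematics, Publish or Perish, 1993, 467--511.

\bibitem[Kiw01]{kiw01} J.~Kiwi, \emph{Rational laminations of complex
polynomials}, Contemp. Math. \textbf{269} (2001), 111--154.

\bibitem[Kiw04]{kiw04} J.~Kiwi, \emph{$\mathbb R$eal laminations and the
topological dynamics of complex polynomials}, Adv. Math. \textbf{184}
(2004), 207--267.

\bibitem[Kiw05]{kiw05} J.~Kiwi, \emph{Combinatorial continuity in complex
polynomial dynamics}, Proc. London Math. Soc. \textbf{91} (2005),
215--248.

\bibitem[KvS09]{kvs09} O.~Kozlovski, S.~van Strien, \emph{Local
connectivity and quasi-conformal rigidity of non-renormalizable
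polynomials}, Proc. London Math. Soc. \textbf{99} (2009), 275--296.

\bibitem[Lav89]{lav89} P.~Lavaurs, \emph{Syst\`emes dynamiques
holomorphes: explosion de points p\'eriodiques paraboliques}, Thesis,
Universit\'e Paris-Sud, 1989.

\bibitem[McM94]{mcm94} C.~McMullen, \emph{Complex Dynamics and
Renormalization}, Ann. of Math. Studies \textbf{135}, Princeton, 1994.

\bibitem[Mil06]{mil06} J.~Milnor, \emph{Dynamics in One Complex
Variable}, 3rd ed., Princeton, 2006.

\bibitem[Ros60]{ros60} H.~Rossi, \emph{The local maximum modulus
principle}, Ann. of Math. \textbf{72} (1960), 1--11.

\bibitem[Sil07]{sil07} J.~Silverman, \emph{The Arithmetic of Dynamical
Systems}, Springer, 2007.

\bibitem[Thu09]{thu09} W.~Thurston, \emph{On the geometry and dynamics of
iterated rational maps}, in: Complex Dynamics: Families and Friends,
A~K~Peters, 2009.

\bibitem[T+20]{thu20} W.~Thurston, H.~Baik, Y.~Gao, J.~Hubbard,
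K.~Lindsey, L.~Tan, D.~Thurston, \emph{Degree-$d$-invariant laminations},
in: What's Next?, Ann. of Math. Studies \textbf{205}, Princeton, 2020.

\end{thebibliography}

\end{document}
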